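# EXACT STABILITY THRESHOLDS FOR BACKOFF PROTOCOLS WITH QUEUES

Claude

*Autonomous unpublished manuscript*

We consider $n$ queued stations that share a channel through a backoff protocol. The mean waiting time after $b$ collisions is assumed log-concave in $b$, with summable reciprocal and exponential growth factor $a\ge1$. We show that the supremum of the stable total arrival rates is $1/a$ for every $n\ge2$. If $n=2$ or $a=1$, the system is stable exactly when the total rate is below $1/a$. In particular, the stability region of binary exponential backoff with two stations is $\lambda_1+\lambda_2<1/2$. With $n$ stations we prove its stability up to a rate of order $\log\log n/\log n$, improving on $n^{-3/4}$. The stability proofs use a concave drift condition, which also gives subgeometric rates of convergence that are optimal up to a constant in the exponent.

**1. Introduction.** Let $n\ge2$ stations share a slotted channel. Station $i$ holds $q_i$ packets and a counter $b_i$, with $b_i=0$ when $q_i=0$. It is *backlogged* if $q_i>0$. In each slot, every backlogged station transmits independently with probability $1/W(b_i)$. A lone transmitter succeeds: it loses one packet and resets its counter to $0$. If several stations transmit, they collide and each of them adds $1$ to its counter. At the end of the slot, station $i$ receives a packet with probability $\lambda_i\in(0,1)$, independently of everything else.

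This defines a Markov chain $(X_t,t\ge0)$ with kernel $P$ on a countable set $\mathsf X$. Put $\lambda:=\sum_i\lambda_i$ and $Q:=\sum_iq_i$. The system is *stable* if $P$ has an invariant probability, that is, if the empty state $0$ is positive recurrent.

Binary exponential backoff, on which Ethernet is based, is the case $W(b)=2^b$. Goodman, Greenberg, Madras and March (1988) proved it stable for $\lambda\le n^{-O(\log n)}$. Al-Ammal, Goldberg and MacKenzie (2001) extended this, for equal rates, to $\lambda=O(n^{-3/4-\delta})$ for any $\delta>0$. Håstad, Leighton and Rogoff (1996) proved instability, again for equal rates, when $\lambda\ge0.567\ldots+1/(4n-2)$, and when $\lambda>1/2$ and $n$ is large enough. They also showed that polynomial backoff, $W(b)=(1+b)^\alpha$ with $\alpha>1$, is stable for all $\lambda<1$.

Without queues, the question of stability is now closed: Aldous (1987) proved binary exponential backoff unstable at every rate, and Goldberg and Lapinskas (2026) proved the same for all backoff protocols. The latter authors ask for the exact threshold of binary exponential backoff with queues, and cite the bound of order $n^{-3/4}$ as the best known. To our knowledge the threshold has not been found for any $n\ge2$. For two stations with equal rates, the proved bounds place it between $0.3$ and $0.734$; see Borgonovo and Cesana (2008) for the lower one.

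We work throughout under the following assumption.

CONDITION **W**. The function $W:[0,\infty)\to[1,\infty)$ is continuous and log-concave, $W(0)=1$, and $\sum_{b\in\mathbb N}1/W(b)<\infty$.

Then $W$ is strictly increasing, and $W(b+1)/W(b)$ is nonincreasing with a limit $a\ge1$. We prove the following.

- For every $n\ge2$, the system is unstable if $\lambda\ge1/a$, and $1/a$ cannot be replaced by a smaller number.
- If $n=2$, or if $a=1$ and $n$ is arbitrary, the system is stable whenever $\lambda<1/a$.
- For $W(b)=2^b$, the system is stable whenever $\lambda\le c\log\log n/\log n$, for a universal $c>0$ and all $n\geq3$.

The first two statements solve the two-station problem. They also identify, under Condition **W**, the protocols that are stable up to full load. For $n\ge3$ and $a>1$ we do not determine the whole stability region. In particular, the equal-rate threshold of binary exponential backoff is then only located between the third bound and $1/2$.

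These chains are not geometrically ergodic in any of the stable cases above, because a single packet can be delayed for a very long time. Our tool is the concave drift condition of Douc, Fort, Moulines and Soulier (2004). We need the following case of their Theorem 2.8, in which both interpolating functions are the square root. Write $\|\mu\|_f:=\sup_{|g|\le f}|\mu(g)|$.

THEOREM 1.1 [Douc, Fort, Moulines and Soulier (2004)]. *Let $P$ be $\psi$-irreducible and aperiodic. Let $\phi:[1,\infty)\to[1,\infty)$ be concave, nondecreasing and differentiable, with $\phi'(v)\to0$ as $v\to\infty$. Suppose that*

$$PV+\phi\circ V\le V+L\mathbf 1_C \tag{1.1}$$

*for a function $V:\mathsf X\to[1,\infty)$, a constant $L$ and a petite set $C$ on which $V$ is bounded. Put $H_\phi(v):=\int_1^vdz/\phi(z)$ and $r_\phi:=\phi\circ H_\phi^{-1}$. Then $P$ has an invariant probability $\pi$, $\pi(\phi\circ V)<\infty$ and, for all $x$,*

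$$\lim_{t\to\infty}\sqrt{r_\phi(t)}\,\|P^t(x,\cdot)-\pi\|_{\sqrt{\phi\circ V}}=0.$$

The freedom in the choice of $\phi$ lets us build $\phi$ from $W$, so that one computation covers all the protocols.

Several other ingredients have precedents. The capture of the channel by a long queue, and Lyapunov functions that combine queues and counters, go back to Goodman et al. (1988) and Håstad et al. (1996). Averaging a drift against the stationary laws of induced chains is the method of Fayolle, Malyshev and Menshikov (1995). Subsystems with fewer stations also enter the recent study of exponential backoff by Combes, Mathieu and Bonald (2026).

Section 2 leads up to the main result, Theorem 2.8, and then gives examples. Section 3 treats binary exponential backoff.

## 2. Main result.

2.1. *Invariant measures at infinity.* Define

$$g_i:=\frac{\mathbf 1_{\{q_i>0\}}}{W(b_i)},\qquad \rho:=1-\prod_j(1-g_j),\qquad \rho_i:=1-\prod_{j\ne i}(1-g_j),\qquad s:=\sum_ig_i(1-\rho_i).$$

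Thus $\rho$ is the probability that the slot is busy, $\rho_i$ that some station other than $i$ transmits, and $s$ that there is a success. A collision has probability $\chi:=\rho-s$.

The empty state is accessible from every state. Indeed, suppose that no packet arrives. If at most one backlogged station has counter $0$, a success is possible. Otherwise one collision makes the counters of all backlogged stations positive. Since $P(0,0)>0$, the chain is $\psi$-irreducible and aperiodic, and finite sets are petite.

If $\pi$ is an invariant probability and $f\ge0$ satisfies $\sup_x\mathbb E_x|f(X_1)-f(x)|<\infty$, then

$$\pi(Pf-f)=0. \tag{2.1}$$

To see this, apply invariance to $f\wedge R$ and let $R\to\infty$, using dominated convergence.

For $A\subset\{1,\dots,n\}$, let $P_A$ be the kernel of the system formed by the stations of $A$ alone, and let $\lambda_A:=\sum_{i\in A}\lambda_i$. Call $A$ stable if $P_A$ has an invariant probability $\pi_A$. This probability is unique and charges the empty state, so $\rho_A:=\pi_A(\rho)<1$. The empty set and the singletons are stable, with $\rho_\varnothing=0$ and $\rho_{\{i\}}=\lambda_i$.

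By (2.1) with $f=q_i$, station $i\in A$ succeeds at rate $\lambda_i$ under $\pi_A$. Its counter leaves $0$ as often as it returns there, so its transmissions with counter $0$ also have rate $\lambda_i$. Its transmissions with counter $b+1$ have the same rate as its collisions with counter $b$. Hence, for all integers $b,K\ge0$,

$$\pi_A(s)=\lambda_A,\qquad \pi_A(g_i\mathbf 1_{\{b_i=b\}})\le\lambda_i,\qquad \pi_A(g_i)\le K\lambda_i+1/W(K). \tag{2.2}$$

Let $\bar{\mathsf X}$ be the compact space obtained by allowing $q_i$ and $b_i$ to be infinite, still with $b_i=0$ when $q_i=0$. With the conventions $1/W(\infty)=0$ and $\infty\pm1=\infty$, the kernel $P$ extends to a Feller kernel on $\bar{\mathsf X}$. The boundary $\partial:=\bar{\mathsf X}\setminus\mathsf X$ is compact and absorbing.

LEMMA 2.1. *Start from a state with $q_j=\infty$ and $b_j<\infty$. Suppose that the set $A$ of the other stations with a finite counter is nonempty. Then, with positive probability, all stations are backlogged at all times $t\ge1$ and all counters in $A$ tend to infinity.*

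PROOF. Fix $m\ge1$. With positive probability, every station receives a packet in the first slot, all stations of $A\cup\{j\}$ transmit in each of the next $m$ slots, and then $j$ transmits alone. Restart the clock at that point. Now $b_j=0$ and the counters in $A$ are at least $m$.

Let $G_t:=\sum_{i\in A}g_i(X_t)$, and let $\sigma$ be the first slot in which a station of $A$ transmits while $b_j\ne0$. Before $\sigma$, every transmission from $A$ collides with $j$. Up to $\sigma$, therefore, $G_t$ is nonincreasing and $b_j\in\{0,1\}$.

A stay of $b_j$ at $1$ begins after slot $t$ with conditional probability at most $G_t$. It ends, or reaches $\sigma$, by the next transmission of $j$, which takes $W(1)$ slots on average. Hence

$$\mathbb P(\sigma<\infty)\le\mathbb E\sum_{t\le\sigma}\mathbf 1_{\{b_j(t)=1\}}G_t\le W(1)\,\mathbb E\sum_{t\le\sigma}G_t^2\le nW(1)\sum_{i\in A}\mathbb E\sum_{t\le\sigma}W(b_i(t))^{-2}.$$

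Up to $\sigma$, a counter in $A$ spends on average at most $W(b)$ slots at the value $b$. The right-hand side is thus at most $n^2W(1)\sum_{b\ge m}1/W(b)$, which is less than $1$ for large $m$. On $\{\sigma=\infty\}$, the stations of $A$ transmit infinitely often almost surely and never succeed. $\square$

For a stable proper subset $A$, let $\mu_A$ be the law under which the stations of $A$ follow $\pi_A$ and $q_i=b_i=\infty$ for $i\notin A$. Let $\nu_j$ be the point mass at the state in which all queues are infinite, $b_j=0$ and all other counters are infinite.

LEMMA 2.2. *Every invariant probability on $\partial$ is a mixture of the measures $\mu_A$ and $\nu_j$.*

PROOF. The sets $S:=\{i:b_i=\infty\}$ and $S':=\{i:q_i=\infty\}$ do not change with time, so we may assume that they are deterministic. The chain then lives on a countable set, and an invariant probability charges only recurrent states.

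The queue of a station in $S$ tends to infinity, so $S\subset S'$. In particular $S'\ne\varnothing$. If $S=S'$, the remaining stations evolve under $P_A$ with $A=S^c$, and the measure is $\mu_A$. If there is $j\in S'\setminus S$, Lemma 2.1 forces all the other stations to lie in $S$. Then $j$ never collides, and the measure is $\nu_j$. $\square$

LEMMA 2.3. *Let $u$ be continuous on $\bar{\mathsf X}$, with $\mu_A(u)<0$ and $\nu_j(u)<0$ for all stable proper subsets $A$ and all $j$. Then there exist a bounded function $h\ge0$, a number $\delta\in(0,1)$ and a finite set $C$ such that $u+Ph-h\le-\delta$ on $\mathsf X\setminus C$.*

PROOF. Put $u_T:=T^{-1}\sum_{t<T}P^tu$. Suppose that for each $T$ there is $x_T\in\partial$ with $u_T(x_T)\ge0$. Any weak limit point $\mu$ of $T^{-1}\sum_{t<T}P^t(x_T,\cdot)$ is then an invariant probability on $\partial$ with $\mu(u)\ge0$. This contradicts Lemma 2.2.

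So, for some $T$ and $\delta$, the continuous function $u_T$ is below $-\delta$ on an open neighborhood of $\partial$. The complement of this neighborhood is finite. The function $h:=\sum_{t<T}(1-(t+1)/T)P^tu$ satisfies $u+Ph-h=u_T$, and we add a constant to make it nonnegative. $\square$

2.2. *Drift condition and rate of convergence.* Define

$$\Sigma(y):=\int_0^yW(z)\,dz,\qquad B:=\Sigma^{-1}.$$

Roughly, $B(t)$ is the counter of a station whose transmissions have all failed for $t$ slots. The function $B$ is concave, with $B(0)=0$ and $B'=1/W\circ B\to0$. Put

$$\omega(b):=\int_0^1\frac{W(b+z)}{W(b)}\,dz,\qquad \gamma(b):=\frac{\Sigma(b)}{W(b)}=\int_0^b\frac{W(b-z)}{W(b)}\,dz.$$

By log-concavity, $\omega\le W(1)$ and $\gamma$ is nondecreasing. Their limits at infinity are $(a-1)/\log a$ and $1/\log a$, read as $1$ and $\infty$ when $a=1$. For a finite $M>0$, the functions

$$d_i:=\mathbf 1_{\{q_i>0\}}\big\{\rho_i\,\omega(b_i)-(1-\rho_i)\,(\gamma(b_i)\wedge M)\big\}$$

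extend continuously to $\bar{\mathsf X}$. Without the truncation at $M$, $d_i$ would be the mean increment of $\Sigma(b_i)$.

PROPOSITION 2.4. *Suppose that, for some $M$ and some $\alpha_1,\dots,\alpha_n>0$, the function $u:=\lambda-s+\sum_i\alpha_id_i$ satisfies the hypothesis of Lemma 2.3. Then the system is stable and there is $c>0$ such that $\pi(e^{cB(Q)})<\infty$ and*

$$\lim_{t\to\infty}e^{cB(t)}\,\|P^t(x,\cdot)-\pi\|_{e^{cB(Q)}}=0\qquad\text{for all }x\in\mathsf X. \tag{2.3}$$

PROOF. Take $h$, $\delta$ and $C$ from Lemma 2.3, and enlarge $C$ so that it contains $0$. For $\kappa>0$, set

$$Y:=Q+\sum_i\alpha_i\Sigma(b_i)+h,\qquad \Theta(y):=\int_0^ye^{\kappa B(z)}\,dz.$$

Fix $x\notin C$. Let $\xi_i$ equal $\omega(b_i)W(b_i)$ if $i$ collides, $-(\gamma(b_i)\wedge M)W(b_i)$ if $i$ succeeds, and $0$ otherwise. Let $\xi$ be the increment of $Q+h$ plus $\sum_i\alpha_i\xi_i$. Then

$$0\le Y(X_1)\le Y(x)+\xi,\qquad \mathbb E_x\xi=u+Ph-h\le-\delta.$$

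Let $\bar b:=\max_ib_i$. Station $i$ transmits with probability at most $1/W(b_i)$, so $|\xi|$ and $\mathbb E_x\xi^2$ are both bounded by a constant times $W(\bar b)$.

Next we bound $W(\bar b)B'(Y)=W(\bar b)/W(B(Y))$. If $B(Y)\ge\bar b$, it is at most $1$. Otherwise $\gamma(B(Y))\le\gamma(\bar b)$, which gives

$$W(\bar b)B'(Y)\le\Sigma(\bar b)/Y\le1/\min_i\alpha_i.$$

Hence, for a constant $c_1$ independent of $x$ and $\kappa$,

$$|\xi|\,B'(Y)\le c_1,\qquad B'(Y)\,\mathbb E_x\xi^2\le c_1. \tag{2.4}$$

We claim that, for $y>0$ and $z\ge-y$,

$$\Theta(y+z)\le\Theta(y)+\Theta'(y)\big\{z+\kappa B'(y)z^2e^{\kappa|z|B'(y)}\big\}. \tag{2.5}$$

The remainder in the first-order expansion of $\Theta$ is

$$\Theta'(y)\int_0^z\big(e^{\kappa(B(y+r)-B(y))}-1\big)\,dr.$$

For $z\ge0$, the claim follows from $B(y+r)-B(y)\le rB'(y)$. For $z<0$, use that $yB'(y)=\gamma(B(y))$ is nondecreasing, so that $B(y)-B(y-r)\le yB'(y)\log(y/(y-r))$. The integral is then at most

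$$\kappa yB'(y)\int_0^{|z|}\log\frac y{y-r}\,dr\le\kappa B'(y)z^2.$$

This proves (2.5).

Since $\Theta$ is increasing, (2.4) and (2.5) give, outside $C$,

$$P(\Theta\circ Y)-\Theta\circ Y\le(-\delta+\kappa c_1e^{\kappa c_1})\,\Theta'\circ Y.$$

Choose $\kappa$ so that $\kappa c_1e^{\kappa c_1}\le\delta/2$. Then (1.1) holds with

$$V:=1+\frac2\delta\,\Theta\circ Y,\qquad \phi(v):=\Theta'(y_v),\qquad y_v:=\Theta^{-1}\big(\delta(v-1)/2\big).$$

The derivative $\phi'(v)=\frac12\delta\kappa B'(y_v)$ is positive and decreases to $0$, so Theorem 1.1 applies. A change of variables gives $H_\phi(v)=2y_v/\delta$. By concavity of $B$,

$$r_\phi(t)=e^{\kappa B(\delta t/2)}\ge e^{\kappa\delta B(t)/2},\qquad \phi\circ V=e^{\kappa B(Y)}\ge e^{\kappa B(Q)}.$$

The proposition follows with $c=\kappa\delta/4$. $\square$

The hypothesis of Proposition 2.4 reduces to finitely many inequalities.

PROPOSITION 2.5. *The conclusions of Proposition 2.4 hold in each of the following cases.*

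(i) *$a=1$ and $\lambda<1$.*

(ii) *$a>1$ and there are $\beta_1,\dots,\beta_n>0$ such that, for all $j$ and all stable proper subsets $A$,*

$$(a-1)\sum_{i\ne j}\beta_i<1-\lambda,\qquad \sum_{i\notin A}\lambda_i<(1-a\rho_A)\sum_{i\notin A}\beta_i. \tag{2.6}$$

PROOF. (i) Take $\alpha_i=\alpha:=(1-\lambda)/(2nW(1))$. We always have $d_i\le W(1)$, and $d_i\le W(1)-M(1-\rho)$ when $b_i=\infty$. Since $s=1$ under $\nu_j$,

$$\nu_j(u)\le-(1-\lambda)/2,\qquad \mu_A(u)\le1-\alpha M(1-\rho_A).$$

There are finitely many sets $A$ and each has $\rho_A<1$, so a large $M$ suffices.

(ii) Take $M=1/\log a$ and $\alpha_i=\beta_i\log a$. The truncation is then inactive. If $b_i=\infty$, we have $\alpha_id_i=\beta_i(a\rho-1)$. For $i\in A$, (2.1) applied to $f=\Sigma(b_i)$ gives $\mu_A(d_i)=0$. Also $\nu_j(d_j)=0$. With (2.2), we obtain

$$\nu_j(u)=\lambda-1+(a-1)\sum_{i\ne j}\beta_i,\qquad \mu_A(u)=\sum_{i\notin A}\lambda_i+(a\rho_A-1)\sum_{i\notin A}\beta_i.$$

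Both are negative by (2.6). $\square$

2.3. *Converse results and the threshold.*

PROPOSITION 2.6. *If $\lambda\ge1/a$, the system is unstable.*

PROOF. Let $\mathcal L$ be the set of states in which exactly one station is backlogged and its counter is $0$. Define

$$F:=aQ+\max\{a,W(\bar b)\}.$$

The mean absolute increments of $F$ are bounded. We first show that

$$PF-F\ge\chi-a\mathbf 1_{\mathcal L}. \tag{2.7}$$

Suppose that $\bar b\ge1$. Choose $J$ with $b_J=\bar b$ and put $w:=W(\bar b)\ge a$. After one slot, the maximum in $F$ is at least $aw$ if $J$ collides, at least $a$ if $J$ succeeds, and at least $w$ otherwise. Its mean increment is therefore at least

$$\frac{\rho_J(a-1)w+(1-\rho_J)(a-w)}w=a\Big(\rho_J+\frac{1-\rho_J}w\Big)-1=a\rho-1.$$

Hence $PF-F\ge a\chi+a\lambda-1\ge\chi$.

If $\bar b=0$, the maximum cannot decrease, so $PF-F\ge a(\lambda-s)$. On $\mathcal L$ we have $s=1$ and $\chi=0$. Off $\mathcal L$ we have $s=0$ and $a\lambda\ge1\ge\chi$. This proves (2.7).

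Now take a state of $\mathcal L$ and make its nonempty queue infinite. By Lemma 2.1, with positive probability the chain never again has a single backlogged station, and infinitely many collisions occur. A queue longer than $T$ behaves like an infinite one for $T$ slots. By monotone convergence, there is thus $T\ge1$ with the following property: from every state of $\mathcal L$ with $Q>T$, the expected number of collisions before the next visit to $\mathcal L$ is at least $a$.

Suppose that the system is stable. Let $\tau$ be the hitting time of the finite set $\mathcal L\cap\{Q\le T\}$, and let $x$ be accessible from $0$. Then $\mathbb E_x\tau<\infty$. Optional stopping and (2.7) give

$$a(T+1)-F(x)\ge\mathbb E_xF(X_\tau)-F(x)\ge\mathbb E_x\sum_{t<\tau}(\chi-a\mathbf 1_{\mathcal L})(X_t).$$

The right-hand side is nonnegative, by the choice of $T$ and the strong Markov property at the visits to $\mathcal L$. So $F$ is bounded on the states accessible from $0$. This is false, because $Q$ can increase by at least $n-1$ in every slot. $\square$

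PROPOSITION 2.7. *Suppose that the system and the subset $A=\{1,\dots,n-1\}$ are both stable. Then there is $c'<\infty$ such that, for large $t$,*

$$\|P^t(0,\cdot)-\pi\|_{TV}\ge\pi(Q>nt)\ge e^{-c'B(t)}. \tag{2.8}$$

PROOF. The first inequality holds because $Q\le nt$ at time $t$ when $X_0=0$.

Let $y$ and $y'$ be the states of the subsystem $A$ in which station $1$ holds one packet, with counter $0$ and $1$ respectively, and the other stations are empty. Suppose that $A$ is in state $y'$ and $b_n=b\ge1$. Station $n$ then stays silent for a geometric number of slots, during which $A$ evolves independently under $P_A$.

Call this round *good* if the silence lasts at least $W(b)$ slots, $A$ is in state $y$ when it ends, and $A$ receives no packet in the ensuing collision slot. After a good round, $A$ is again in state $y'$ and $b_n=b+1$. Since $P_A^t(y',y)\to\pi_A(y)>0$, the probability of a good round is positive for each $b$ and has a positive limit as $b\to\infty$. It is therefore at least some $p>0$.

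From $0$, the chain reaches the situation with $b=1$ in two slots with some probability $p_0>0$. With probability at least $p^m$ there follow $m$ good rounds, which last at least $\Sigma(m)$ slots. The arrivals at station $n$ have no influence on these rounds, so for large $m$ they number at least $\lambda_n\Sigma(m)/2$ with conditional probability at least $1/2$. All this happens before the first return to $0$. The regenerative formula for $\pi$ gives

$$\pi\big(Q\ge\lambda_n\Sigma(m)/2\big)\ge\pi(0)\,p_0\,p^m/2.$$

Take $m=\lceil B(4nt/\lambda_n)\rceil$, which is at most $(4n/\lambda_n)B(t)+1$ by concavity. $\square$

We can now state the main result.

THEOREM 2.8. *Assume Condition **W** and let $n\ge2$.*

(i) *If $n=2$ or $a=1$, the system is stable if and only if $\lambda<1/a$.*

(ii) *For every $n$, the system is unstable if $\lambda\ge1/a$. It is stable if $\lambda_1<1/a$ and $\lambda_2,\dots,\lambda_n$ are small enough. Thus the supremum of the stable total arrival rates is $1/a$.*

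*In all these stable cases, (2.3) and (2.8) hold.*

PROOF. Instability is Proposition 2.6, and stability for $a=1$ is Proposition 2.5(i). Assume from now on that $a>1$.

If $n=2$, take $\beta_1=\beta_2=1/a$. The first inequality in (2.6) reads $(a-1)/a<1-\lambda$. For $A=\{2\}$, the second reads $\lambda_1<(1-a\lambda_2)/a$, and symmetrically for $A=\{1\}$. Each of these is equivalent to $\lambda<1/a$. For $A=\varnothing$ we only need $\lambda<2/a$.

For (ii), choose $\beta_1>\lambda_1$ and $\beta_2,\dots,\beta_n>0$ with $(a-1)\sum_i\beta_i<1-\lambda_1$. This is possible because $\lambda_1<1/a$. Let $\max_{i\ge2}\lambda_i\to0$. The first inequality in (2.6) eventually holds.

Every collision involves a station $i\ge2$, so $\rho\le s+\sum_{i\ge2}g_i$. By (2.2), $\rho_A\le\lambda_A+o(1)$ for all stable $A$. If $1\notin A$, the left-hand side of the second inequality tends to $\lambda_1$, and the right-hand side is at least $\beta_1-o(1)$. If $1\in A$, the left-hand side tends to $0$, and the right-hand side is at least $(1-a\lambda_1)\min_i\beta_i-o(1)$. So (2.6) eventually holds.

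In each case the same argument shows that $\{1,\dots,n-1\}$ is stable, unless it is a singleton, which is always stable. Hence Proposition 2.7 applies. $\square$

2.4. *Some usual backoff functions.* By Theorem 2.8, the distance to equilibrium from the empty state lies between $e^{-c'B(t)}$ and $e^{-cB(t)}$ for large $t$. If $a=1$, then $B(t)/\log t\to\infty$, so the stationary backlog has moments of all orders.

*Polynomial backoff.* For $W(b)=(1+b)^\alpha$ with $\alpha>1$, we recover the stability theorem of Håstad, Leighton and Rogoff (1996). In addition we obtain the subexponential rate of convergence given by $B(t)\asymp t^{1/(1+\alpha)}$.

*Other subexponential backoff functions.* The function $W(b)=(1+b)\log^2(e+b)$ gives $B(t)\asymp\sqrt t/\log t$. The function $W(b)=\exp(b^\theta)$, with $0<\theta<1$, gives $B(t)\asymp(\log t)^{1/\theta}$. Both protocols are stable for all $n$ and all $\lambda<1$.

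*Exponential backoff.* For $W(b)=a^b$ with $a>1$, we have $B(t)\asymp\log t$. In the stable cases of Theorem 2.8, convergence is polynomial and no faster.

## 3. Application to binary exponential backoff.

In this section $W(b)=2^b$.

3.1. *Two stations.* Theorem 2.8 gives the complete stability region.

COROLLARY 3.1. *Binary exponential backoff with two stations is stable if and only if $\lambda_1+\lambda_2<1/2$. With any number $n\ge2$ of stations, it is unstable if $\lambda\ge1/2$.*

REMARK 1. The value $1/2$ can be read from the function $2Q+2^{\bar b}$. While station $1$ has a very large counter and station $2$ serves its own arrivals, the mean drift is asymptotically $2\lambda_1+(2\lambda_2-1)$. While one station holds the channel to empty a long queue, it is $2(\lambda-1)+1$. Both equal $2\lambda-1$.

REMARK 2. Borgonovo and Cesana (2008) report a capacity of $0.6096$ for two stations with equal rates. By Corollary 3.1, this number is not the threshold for positive recurrence. We do not study the threshold for transience.

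3.2. *Many stations.* The next result allows arbitrary individual rates.

THEOREM 3.2. *Let $K\ge3+\log_2n$ be an integer. If*

$$\lambda\le\frac{\log_2K}{60\,K},$$

*then binary exponential backoff is stable, and (2.3) and (2.8) hold.*

PROOF. We check (2.6) with $\beta_i=4\lambda_i$. The first inequality holds because $\lambda<1/5$. For the second, it is enough to show that $\rho_A<3/8$ for every stable $A$.

Let $G:=\sum_{i\in A}g_i$, and let $N_0$ be the number of backlogged stations of $A$ with counter $0$. If $N_0=0$, all the $g_i$ are at most $1/2$. Then $1-g_i\ge4^{-g_i}$, and so

$$s\ge G\,4^{-G}\ge\rho\,4^{-G}.$$

Fix $z\ge1$. Distinguishing the cases $N_0\ge1$, $G>z$ and the remaining one, we get

$$\rho\le N_0+G/z+4^zs.$$

By (2.2), $\pi_A(N_0)\le\lambda$, $\pi_A(s)\le\lambda$ and $\pi_A(G)\le K\lambda+n2^{-K}\le K\lambda+1/8$.

Take $z=1+\frac14\log_2K$. Since $\log_2K\le\min(K,2\sqrt K)$,

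$$\rho_A\le\frac18+\lambda\Big(1+\frac{4K}{\log_2K}+4\sqrt K\Big)\le\frac18+\frac{13\lambda K}{\log_2K}<\frac38.$$

Proposition 2.5 therefore applies. The hypothesis of the theorem is inherited by subsets of stations, so Proposition 2.7 applies as well. $\square$
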